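\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ab}{\mathcal{A}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\mdeg}{mdeg}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Tameness of automorphisms of $\C^{n}$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomial automorphism of $\C^{n}$ is called tame if it is a composition of
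affine and elementary automorphisms. For $n\leq 3$ tameness can be recognized by
repeatedly lowering the multidegree.

We answer the following question: \textit{can tame automorphisms be recognized in
every dimension?} We prove that for every sufficiently large $n$ no algorithm
decides whether an automorphism of $\C^{n}$ with integer coefficients is tame. For
automorphisms with algebraic coefficients the problem is undecidable already within
one fixed multidegree. In particular, the reduction theory of Shestakov and Umirbaev
has no effective analogue in high dimension.

We also show that tameness depends on the ground field in the strongest way: for
every projective variety $W$ over a field $k$ of characteristic zero there is a
polynomial automorphism over $k$ which is tame over an extension $K$ of $k$ if and
only if $W$ has a $K$-point.
\end{abstract}

\maketitle

\setcounter{section}{-1}

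\section{Introduction}

This paper is concerned with the problem of telling, from the components of a
polynomial automorphism $F=(F_{1},\ldots ,F_{n})$ of $\C^{n}$, whether $F$ is tame.

In dimension two all automorphisms are tame, by the theorem of Jung \cite{Jung} and
van der Kulk \cite{Kulk}, and a decomposition is found by lowering the multidegree
$\mdeg F=(\deg F_{1},\ldots ,\deg F_{n})$ step by step. In dimension three Shestakov
and Umirbaev \cite{SU} showed that every non-affine tame automorphism admits a
reduction from a short list. They deduced that the Nagata automorphism is wild (that
is, not tame), and that there is an algorithm recognizing the tame automorphisms of
$\C^{3}$. Kuroda refined this theory \cite{Kuroda} and recently extended it to
characteristic $p\geq 7$ \cite{Kuroda2}. Kara\'{s} \cite{Karas} turned it into
numerical tests. For instance, he found all multidegrees of tame automorphisms of
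$\C^{3}$ with smallest entry $3$ or $5$, and with Zygad\l o \cite{KZ} he gave
infinitely many automorphisms whose wildness can be read off from the multidegree
alone.

Much less is known for $n\geq 4$. The Nagata automorphism becomes tame after adding a
variable \cite{Smith}, and every automorphism of $\C^{3}$ fixing a variable becomes
tame after adding sufficiently many \cite{BEW}. Even the existence of wild
automorphisms for $n\geq 4$ is listed as open in \cite{Kuroda2}. The natural hope is
for a reduction theory in every dimension. It would recognize tame automorphisms, and
it would make the method of \cite{Karas} available for $\C^{n}$.

Our main result says that this hope cannot be realized. There is a number $n_{0}$
such that for each $n\geq n_{0}$ \emph{no algorithm decides whether an automorphism
of $\C^{n}$ with integer coefficients is tame} (Theorem \ref{tw_main}). The problem
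is equivalent to the halting problem. Knowing the multidegree does not help: for
automorphisms with algebraic coefficients, tameness is undecidable within \emph{one
fixed multidegree} (Theorem \ref{tw_fixed}). On the way we show that the existence of
a rational point on any projective variety can be expressed as the tameness of a
single automorphism (Theorem \ref{tw_points}). Thus there are automorphisms which are
wild over $\mathbb{R}$ and tame over $\C$.

All our automorphisms have the shape of Nagata's example:
\begin{equation*}
(z,x,y)\mapsto \left( z,\ x+2hyR^{2}+ah^{2}R^{4},\ y+ahR^{2}\right) ,\qquad
R=ax-y^{2},
\end{equation*}
where $a$ and $h\neq 0$ are polynomials in $z=(z_{1},\ldots ,z_{m})$. We prove that
such a map is wild if no nonzero locally nilpotent derivation annihilates $a$, and
that it is tame if enough simple derivations annihilate $a$. Then we construct $a$
and $h$ for which this alternative is governed by a Diophantine equation.

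Several ideas come from earlier work. Passing to the leading part of a locally
nilpotent derivation is the method of Makar-Limanov \cite{ML}. Our criterion for
tameness is a double application of the commutator argument of Smith \cite{Smith}.
Integers were encoded by points of elliptic curves over function fields by Denef
\cite{Denef} and, over $\C$, by Kim and Roush \cite{KR}. The use of conics and Tsen's
theorem to encode multiplication is due to Eisentr\"{a}ger \cite{Eis}. We need a form
of her argument in which all equations are projective and the solutions are
everywhere regular, so we give it with full proofs.

The number $n_{0}$ given by the proof is very large, and we do not know whether
tameness is decidable for $n=4$. Nor do we know whether the set
$\mdeg (\Tame (\C^{n}))$ itself is decidable.

Here is the plan of the paper. Section \ref{sec_not} contains the notation. In
section \ref{sec_tools} we prove the criteria for wildness and for tameness; the
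results of \cite{SU} are not used. In section \ref{sec_quadrics} we attach an
automorphism to a system of quadratic forms and draw the consequences concerning the
ground field. In section \ref{sec_number} we translate Diophantine equations into
such systems. The undecidability theorems are proved in sections \ref{sec_integer}
and \ref{sec_fixed}.

\section{Notation and basic definitions\label{sec_not}}

\subsection{Tame automorphisms}

Throughout, $k$ is a field of characteristic zero. An \emph{elementary} automorphism
of $k^{n}$ replaces one variable $X_{i}$ by $cX_{i}+f$ and fixes the others, where
$c\in k^{*}$ and $f$ is a polynomial over $k$ in the other variables. An automorphism
is \emph{tame over $k$} if it is a composition of elementary ones, and \emph{wild
over $k$} otherwise. Affine automorphisms are tame. A \emph{tame coordinate} is a
component of a tame automorphism. We use the same words for the corresponding
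automorphisms of the algebra $k[X_{1},\ldots ,X_{n}]$.

\subsection{Locally nilpotent derivations}

A $k$-derivation $D$ of a $k$-domain $A$ is \emph{locally nilpotent} if every element
of $A$ is annihilated by some power of $D$. Then $\exp D=\sum_{l}D^{l}/l!$ is an
automorphism of $A$. We use the following standard facts (see
\cite[Chapter 1]{Freud}).

\begin{itemize}
\item[(D1)] If $f,g\neq 0$ and $D(fg)=0$, then $Df=Dg=0$.

\item[(D2)] If $f$ divides $Df$, then $Df=0$.

\item[(D3)] If $Df=0$ and $f\neq 0$, then $fD$ is locally nilpotent, and $D$ extends
to a locally nilpotent derivation of $A[1/f]$.

\item[(D4)] If $D^{\prime }$ is locally nilpotent and commutes with $D$, then
$D+D^{\prime }$ is locally nilpotent and
$\exp (D+D^{\prime })=\exp D\circ \exp D^{\prime }$.
\end{itemize}

A \emph{slice} of $D$ is an element $f$ with $Df=1$. If $(F_{1},\ldots ,F_{n})$ is an
automorphism of $k^{n}$, then the partial derivatives
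$\partial /\partial F_{1},\ldots ,\partial /\partial F_{n}$ of
$k[X_{1},\ldots ,X_{n}]=k[F_{1},\ldots ,F_{n}]$ are pairwise commuting locally
nilpotent derivations with slices.

\begin{definition}
Let $B=k[z_{1},\ldots ,z_{m}]$, $m\geq 1$. We call $a\in B$ \emph{rigid} if no
nonzero locally nilpotent derivation of $B$ annihilates $a$.
\end{definition}

A rigid polynomial is not constant. By (D1), the product $z_{1}\cdots z_{m}$ is
rigid.

\subsection{The automorphisms $F_{a,h}$}

Let $B=k[z_{1},\ldots ,z_{m}]$ and $A=B[x,y]$. For a nonzero $a\in B$ put
\begin{equation*}
R=ax-y^{2},\qquad
\delta =a\frac{\partial }{\partial y}+2y\frac{\partial }{\partial x}.
\end{equation*}
The derivation $\delta $ is locally nilpotent and annihilates $B$ and $R$. For a
nonzero $h\in B$ we define
\begin{equation}
F_{a,h}=\exp (hR^{2}\delta )=
\left( z_{1},\ldots ,z_{m},\ x+2hyR^{2}+ah^{2}R^{4},\ y+ahR^{2}\right) .
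\label{row_F}
\end{equation}
This is an automorphism of $k^{m+2}$ with inverse $F_{a,-h}$.

\section{Main tools\label{sec_tools}}

In this section $B$, $A$, $a$, $R$ and $\delta $ are as above.

\subsection{Leading parts of derivations}

Let $k(z)$ be the field of fractions of $B$. Since $x=(R+y^{2})/a$, the ring $A$ is
contained in the polynomial ring $k(z)[y,R]$. Let $\mu $ be the weighted degree on
$k(z)[y,R]$ for which the nonzero elements of $k(z)$ have degree $0$ and
\begin{equation*}
\mu (y)=1,\qquad \mu (R)=\rho ,\qquad \text{where }\rho =1/\sqrt{2}.
\end{equation*}
All we use about $\rho $ is that it is irrational and $\frac{1}{2}<\rho <1$. Every
nonzero $f$ has $\mu (f)\geq 0$, and has a single term $\ol{f}=cy^{i}R^{j}$ of
highest degree, where $c\in k(z)^{*}$. We write $\partial _{y}$ and $\partial _{R}$
for the partial derivatives of $k(z)[y,R]$; thus $\partial _{y}R=0$.

Because $y^{2}=ax-R$, the $B$-module $A$ is spanned by the elements
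\begin{equation}
x^{l}y^{\varepsilon }R^{j},\qquad l,j\geq 0,\quad \varepsilon \in \{0,1\}.
\label{row_basis}
\end{equation}
Their leading terms $a^{-l}y^{2l+\varepsilon }R^{j}$ have pairwise different degrees.
Hence the degree of a $B$-linear combination of the elements (\ref{row_basis}) is the
largest of the degrees of its summands, and the graded ring associated with
$(A,\mu )$ is the following subring of $k(z)[y,R]$:
\begin{equation*}
G=B[y,R,y^{2}/a]=\bigoplus_{i,j\geq 0}G_{i,j},\qquad
G_{i,j}=B\cdot a^{-\lfloor i/2\rfloor }y^{i}R^{j}.
\end{equation*}
We put $G_{i,j}=0$ if $i<0$ or $j<0$.

Let $D$ be a nonzero $k$-derivation of $A$, and let $\mu (D)$ be the maximum of
$\mu (Df)-\mu (f)$ over $f\in \{z_{1},\ldots ,z_{m},x,y,R\}$. Expanding in the
elements (\ref{row_basis}) and using the Leibniz rule, we get
\begin{equation}
\mu (Df)\leq \mu (f)+\mu (D)\qquad \text{for all }f\in A.  \label{row_deg}
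\end{equation}
So $D$ induces a nonzero homogeneous derivation $\ol{D}$ of $G$. It sends $\ol{f}$ to
$\ol{Df}$ if equality holds in (\ref{row_deg}), and to $0$ otherwise. Writing
$\mu (D)=i_{0}+j_{0}\rho $ with $i_{0},j_{0}\in \Z$, we have
$\ol{D}(G_{i,j})\subset G_{i+i_{0},j+j_{0}}$. The following are immediate from the
definition: if $Df=0$, then $\ol{D}(\ol{f})=0$; if $D$ is locally nilpotent, then so
is $\ol{D}$; and if $D$ and $D^{\prime }$ commute, then so do $\ol{D}$ and
$\ol{D^{\prime }}$.

\subsection{A criterion for wildness}

Our aim here is the following result.

\begin{theorem}
\label{tw_wild}If $a$ is rigid and $0\neq h\in B$, then $y+ahR^{2}$ is not a tame
coordinate of $A$. In particular, $F_{a,h}$ is wild.
\end{theorem}

Until the end of this subsection $a$ is rigid. Let us call a derivation $D$ of $A$
\emph{special} if it is locally nilpotent, has a slice, and satisfies
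$\ol{D}(a)=\ol{D}(R)=0$. We need two lemmas.

\begin{lemma}
\label{lem_form}If $D$ is special, then $\ol{D}=cR^{j}\partial _{y}$ with
$0\neq c\in aB$ and $j\geq 1$.
\end{lemma}

\begin{proof}
Write $\mu (D)=i+j\rho $. By (D3), $\ol{D}$ extends to a locally nilpotent derivation
of $G[1/a]=B[1/a][y,R]$.

Suppose that $i\geq 0$. Then $\ol{D}(y)\in G_{i+1,j}$ is divisible by $y$ in
$G[1/a]$, so $\ol{D}(y)=0$ by (D2). As $\ol{D}\neq 0$ and $\ol{D}(R)=0$, it follows
that $\ol{D}(B)\neq 0$. Since $\ol{D}(B)\subset G_{i,j}$, we have $j\geq 0$ and
\begin{equation*}
\ol{D}|_{B}=uE,\qquad u=a^{-\lfloor i/2\rfloor }y^{i}R^{j},
\end{equation*}
where $E$ is a nonzero derivation of $B$ with $E(a)=0$. Now $\ol{D}(u)=0$, so
$\ol{D}^{l}f=u^{l}E^{l}f$ for all $f\in B$ and $l\geq 0$. Thus $E$ is locally
nilpotent, contrary to the rigidity of $a$.

Hence $i<0$, and therefore $\ol{D}(B)=0$. Then $\ol{D}(y)$ is a nonzero element of
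$G_{i+1,j}$. So $i=-1$, $j\geq 0$ and $\ol{D}=cR^{j}\partial _{y}$ with
$0\neq c\in B$. From
\begin{equation*}
\ol{D}(y^{2}/a)=2cyR^{j}/a\in G_{1,j}=B\cdot yR^{j}
\end{equation*}
we obtain $c\in aB$.

It remains to exclude $j=0$. In that case $\mu (D)=-1$. Since $\rho <1$ and $\mu $ is
nonnegative on nonzero elements, (\ref{row_deg}) gives $D(B)=0$, $DR=0$ and
$Dy\in B$. So $Dy=c$, and $DR=0$ yields $Dx=2(c/a)y$. Thus $D(A)$ is contained in the
proper ideal $aA+yA$. This is impossible, because $D$ has a slice.
\end{proof}

\begin{lemma}
\label{lem_commute}Let $D$ be special, and let $D^{\prime }$ be a locally nilpotent
derivation of $A$ which has a slice and commutes with $D$. Then $D^{\prime }$ is
special.
\end{lemma}

\begin{proof}
Write $\ol{D}=cR^{j}\partial _{y}$ as in Lemma \ref{lem_form}. The kernel of $\ol{D}$
in $G$ is $B[R]$, and it is stable under $\ol{D^{\prime }}$. Put
$f=\ol{D^{\prime }}(y)\in G$. Then
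\begin{equation*}
cR^{j}\,\partial _{y}f=\ol{D}\,\ol{D^{\prime }}(y)=\ol{D^{\prime }}\,\ol{D}(y)=
\ol{D^{\prime }}(cR^{j})\in B[R].
\end{equation*}
So $f$ has degree at most $1$ in $y$. This means that $f\in B[R]+B[R]y$, and hence
$\partial _{y}f\in G$. Thus $cR^{j}$ divides $\ol{D^{\prime }}(cR^{j})$ in $G$, and
$\ol{D^{\prime }}(cR^{j})=0$ by (D2). Since $c\in aB$ and $j\geq 1$, (D1) gives
$\ol{D^{\prime }}(a)=\ol{D^{\prime }}(R)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tw_wild}]
Let $n=m+2$ and let $F=(F_{1},\ldots ,F_{n})$ be an automorphism of $k^{n}$. By Lemma
\ref{lem_commute}, either all of the derivations $\partial /\partial F_{i}$ are
special or none of them is. In the first case we call $F$ special. If we replace
$F_{i}$ by $cF_{i}+f$, where $c\in k^{*}$ and $f$ is a polynomial in the other
components, then $\partial /\partial F_{i}$ is only multiplied by $c^{-1}$. Hence,
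for every tame $T$, the automorphism $T\circ F$ is special if and only if $F$ is.

The identity is not special. Indeed, $\partial /\partial x$ is the restriction to $A$
of the homogeneous derivation $a\partial _{R}$, so its leading part sends $R$ to
$a\neq 0$. Consequently, no tame automorphism is special.

Now let $F$ be any automorphism with $F_{i}=y+ahR^{2}$, and let
$D=\partial /\partial F_{l}$ for some $l\neq i$. Since $2\rho >1$, we have
$\ol{F_{i}}=ahR^{2}$. From $DF_{i}=0$ we get $\ol{D}(ahR^{2})=0$, and so $D$ is
special by (D1). Thus $F$ is not tame.
\end{proof}

\subsection{A criterion for tameness}

We extend every derivation $E$ of $B$ to $A$ by putting $Ex=Ey=0$.

\begin{definition}
A locally nilpotent derivation $E$ of $B$ is \emph{admissible} (for $a$) if $E(a)=0$
and $\exp (fE)$ is a tame automorphism of $A$ for every $f\in k[x,y]$.
\end{definition}

\begin{theorem}
\label{tw_tame}Let $0\neq h=E_{1}(u_{1})+\cdots +E_{l}(u_{l})$, where the $E_{i}$ are
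admissible and $u_{i}\in B$. Then $F_{a,h}$ is tame.
\end{theorem}

For a locally nilpotent derivation $D$ of $A$ put
\begin{equation*}
M(D)=\{f\in \ker D:\exp (cfD)\text{ is tame for all }c\in k\}.
\end{equation*}
By (D4) this is a $k$-vector space. The next lemma is the argument of \cite{Smith}.

\begin{lemma}
\label{lem_Smith}Let $D,D^{\prime }$ be commuting locally nilpotent derivations of
$A$, and suppose that $\exp (cD^{\prime })$ is tame for all $c\in k$. Then
$D^{\prime }(M(D))\subset M(D)$.
\end{lemma}

\begin{proof}
Let $f\in M(D)$ and $\theta =\exp (cD^{\prime })$. Since $\theta $ commutes with $D$,
we have $\theta \exp (c^{\prime }fD)\theta ^{-1}=\exp (c^{\prime }\theta (f)D)$ for
all $c^{\prime }\in k$. So $\theta (f)=f+cD^{\prime }f+\cdots $ belongs to $M(D)$ for
every $c\in k$. This is a polynomial in $c$ and $k$ is infinite, hence all its
coefficients belong to $M(D)$.
\end{proof}

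\begin{proof}[Proof of Theorem \ref{tw_tame}]
Let $E$ be admissible, so that $k[x,y]\subset M(E)$. The derivation
$a\,\partial /\partial x$ commutes with $E$, and the exponentials of its scalar
multiples are elementary. Applying Lemma \ref{lem_Smith} repeatedly, we obtain
$a^{j}k[x,y]\subset M(E)$ for all $j\geq 0$. In particular $R^{2}\in M(E)$.

Since $E(a)=0$, the derivations $E$ and $\delta $ commute, and since $\delta (R)=0$,
so do $R^{2}E$ and $\delta $. For $u\in B$ the map
$\exp (u\delta )=(z,\,x+2uy+au^{2},\,y+au)$ is triangular, so $B\subset M(\delta )$.
Lemma \ref{lem_Smith}, with $D=\delta $ and $D^{\prime }=R^{2}E$, gives
$R^{2}E(u)\in M(\delta )$ for all $u\in B$. Adding such elements, we get
$hR^{2}\in M(\delta )$.
\end{proof}

\begin{corollary}
\label{cor_stable}Every $F_{a,h}$ becomes tame after adding one variable.
\end{corollary}

\begin{proof}
For a new variable $z_{m+1}$ take $E=\partial /\partial z_{m+1}$ and $u=hz_{m+1}$.
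\end{proof}

\section{Tameness and zeros of quadratic forms\label{sec_quadrics}}

\subsection{The construction}

Let $T=k[t_{1},\ldots ,t_{g}]$, $g\geq 0$, and let $\OO\supset T$ be a domain which
is a free $T$-module with a basis $\omega _{1}=1,\omega _{2},\ldots ,\omega _{b}$.
Let $q=(q_{1},\ldots ,q_{r})$ be a system of quadratic forms in $N$ variables over
$\OO$. By a \emph{zero} of $q$ we mean a column vector $w\in \OO^{N}$ with
$q_{1}(w)=\cdots =q_{r}(w)=0$. Let $J(q)$ be the ideal of $\OO$ generated by all
coordinates of all zeros of $q$.

We take for $B$ the polynomial ring over $T$ in the variables
\begin{equation*}
s_{l},\quad Y_{il\nu }\qquad (1\leq i,l\leq N,\ 1\leq \nu \leq b).
\end{equation*}
The ring $B^{\prime }=B\otimes _{T}\OO$ is the polynomial ring over $\OO$ in the same
variables. Each $f\in B^{\prime }$ can be written uniquely as
$\sum_{\nu }[f]_{\nu }\omega _{\nu }$ with $[f]_{\nu }\in B$. A $T$-derivation $E$ of
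$B$ extends to an $\OO$-derivation of $B^{\prime }$, and then
$[Ef]_{\nu }=E([f]_{\nu })$.

Let $Y$ be the $N\times N$ matrix over $B^{\prime }$ with entries
$\sum_{\nu }Y_{il\nu }\omega _{\nu }$, and let $Y_{1},\ldots ,Y_{N}$ be its columns.
Put $\sigma =s_{1}\cdots s_{N}$ and
\begin{equation*}
Q_{j}=s_{1}q_{j}(Y_{1})+\cdots +s_{N}q_{j}(Y_{N}),\qquad j=1,\ldots ,r.
\end{equation*}
Finally, define
\begin{equation}
a=t_{1}\cdots t_{g}\,\sigma \prod_{j,\nu }\left( 1+[Q_{j}]_{\nu }\right) ,\qquad
h=[\sigma \det Y]_{1},\qquad F_{q}=F_{a,h}.  \label{row_ah}
\end{equation}
We have $a\neq 0$, because the $[Q_{j}]_{\nu }$ have no constant term. To see that
$h\neq 0$, set $Y_{il\nu }=0$ for $\nu >1$. Thus $F_{q}$ is an automorphism of
$k^{n}$, where
\begin{equation}
n=bN^{2}+N+g+2.  \label{row_n}
\end{equation}
Note that $n$ does not depend on the number $r$ of forms.

\begin{theorem}
\label{tw_reduction}(a) If $J(q)=0$, then $F_{q}$ is wild over $k$, and its last
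component is not a tame coordinate.\newline
(b) If $J(q)=\OO$, then $F_{q}$ is tame over $k$.
\end{theorem}

We treat the two cases in turn.

\subsection{The case $J(q)=0$}

\begin{proof}[Proof of Theorem \ref{tw_reduction}(a)]
By Theorem \ref{tw_wild}, it suffices to show that $a$ is rigid. Suppose that
$E\neq 0$ is a locally nilpotent derivation of $B$ with $E(a)=0$. By (D1), $E$
annihilates all $t_{i}$, $s_{l}$ and $[Q_{j}]_{\nu }$. So $E$ extends to
$B^{\prime }$, we have $E(Q_{j})=0$, and $E(Y)\neq 0$. Thus $\exp (\tau E)(Y)$ is a
polynomial in $\tau $ of some degree $d\geq 1$ with matrix coefficients. Let
$Z_{1},\ldots ,Z_{N}$ be the columns of its leading coefficient. Comparing the
coefficients of $\tau ^{2d}$ in $\exp (\tau E)(Q_{j})=Q_{j}$, we get
\begin{equation}
s_{1}q_{j}(Z_{1})+\cdots +s_{N}q_{j}(Z_{N})=0,\qquad j=1,\ldots ,r.  \label{row_Z}
\end{equation}

Fix a monomial order on the polynomial ring $B^{\prime }$ over $\OO$. For each $l$
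with $Z_{l}\neq 0$, let $m_{l}$ be the largest monomial occurring in the entries of
$Z_{l}$, and let $0\neq w^{(l)}\in \OO^{N}$ be the vector of its coefficients. The
monomials $s_{l}m_{l}^{2}$ are pairwise different, because $s_{l}$ is the only
variable with an odd exponent in $s_{l}m_{l}^{2}$. Choose $l$ for which
$s_{l}m_{l}^{2}$ is largest. The coefficient of this monomial in (\ref{row_Z}) is
$q_{j}(w^{(l)})$. Hence $w^{(l)}$ is a zero of $q$, contrary to $J(q)=0$.
\end{proof}

\subsection{The case $J(q)=\OO$}

Consider the symmetric matrix
\begin{equation*}
\Gamma =s_{1}Y_{1}Y_{1}^{\top }+\cdots +s_{N}Y_{N}Y_{N}^{\top }.
\end{equation*}

\begin{lemma}
\label{lem_Ew}For every zero $w$ of $q$ there is an admissible $T$-derivation $E_{w}$
of $B$ such that
\begin{equation}
E_{w}(\Gamma )=2\sigma \det Y\cdot ww^{\top }.  \label{row_Gamma}
\end{equation}
\end{lemma}

\begin{proof}
For $l=1,\ldots ,N$ put
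\begin{equation*}
\kappa _{l}=\frac{\sigma }{s_{l}}
\det (Y_{1},\ldots ,Y_{l-1},w,Y_{l+1},\ldots ,Y_{N})\in B^{\prime }.
\end{equation*}
By Cramer's rule,
\begin{equation}
\sum_{l}s_{l}\kappa _{l}Y_{l}=\sigma \det Y\cdot w.  \label{row_Cramer}
\end{equation}
Define derivations of $B$ by
\begin{equation*}
\Delta _{l}=\sum_{i,\nu }[\kappa _{l}w_{i}]_{\nu }
\frac{\partial }{\partial Y_{il\nu }},\qquad
E_{w}=\Delta _{1}+\cdots +\Delta _{N}.
\end{equation*}
Thus $\Delta _{l}(Y_{l})=\kappa _{l}w$, and $\Delta _{l}$ annihilates $\OO$, the
variables $s_{i}$ and the other columns of $Y$.

We have $\Delta _{l}(\kappa _{l})=0$, because $\kappa _{l}$ does not involve the
variables of the $l$-th column. For $l^{\prime }\neq l$ we also have
$\Delta _{l^{\prime }}(\kappa _{l})=0$, because this is a multiple of a determinant
with two columns equal to $w$. So each $\Delta _{l^{\prime }}$ annihilates the
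coefficients of each $\Delta _{l}$. It follows that the $\Delta _{l}$ are locally
nilpotent and commute. Hence $E_{w}$ is locally nilpotent, and for $f\in k[x,y]$ the
automorphism $\exp (fE_{w})$ is the composition of the $\exp (f\Delta _{l})$. The map
$\exp (f\Delta _{l})$ adds to each variable of the $l$-th column a polynomial in the
variables outside this column, so it is tame.

By (\ref{row_Cramer}),
\begin{equation*}
E_{w}(\Gamma )=\sum_{l}s_{l}\kappa _{l}\left( wY_{l}^{\top }+Y_{l}w^{\top }\right)
=2\sigma \det Y\cdot ww^{\top }.
\end{equation*}
Let $\ell _{j}$ be the $\OO$-linear form on symmetric matrices for which
$q_{j}(v)=\ell _{j}(vv^{\top })$. Then $Q_{j}=\ell _{j}(\Gamma )$, and so
$E_{w}(Q_{j})=2\sigma \det Y\cdot q_{j}(w)=0$. Therefore $E_{w}$ annihilates every
factor of $a$ in (\ref{row_ah}), and $E_{w}$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tw_reduction}(b)]
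The coordinates of the zeros of $q$ generate the unit ideal, and hence so do their
squares. So there is a finite sum $\sum u\,w_{i}^{2}=1$ in which each summand is
formed from an element $u\in \OO$, a zero $w$ and an index $i$. By (\ref{row_Gamma}),
\begin{equation*}
\sigma \det Y=\sum E_{w}\left( \tfrac{1}{2}u\Gamma _{ii}\right) ,\qquad
\text{and so}\qquad
h=\sum E_{w}\left( \left[ \tfrac{1}{2}u\Gamma _{ii}\right] _{1}\right) .
\end{equation*}
Now apply Theorem \ref{tw_tame}.
\end{proof}

\subsection{Some consequences}

If $\OO$ is a field, then the two cases of Theorem \ref{tw_reduction} are the only
ones. This gives the following.

\begin{theorem}
\label{tw_points}Let $W$ be a projective variety over $k$. There is a polynomial
automorphism $F$ with coefficients in $k$ such that, for every field $K\supset k$,
\begin{equation*}
F\text{ is tame over }K\quad \Longleftrightarrow \quad W(K)\neq \emptyset .
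\end{equation*}
If $W\subset \PP^{N-1}$ is defined by quadrics, one can take $F$ in $N^{2}+N+2$
variables.
\end{theorem}

\begin{proof}
After a Veronese embedding, $W$ is defined by a system $q$ of quadratic forms over
$k$. The formulas (\ref{row_ah}) for $F_{q}$ do not change when $k$ is extended to
$K$. Apply Theorem \ref{tw_reduction} over $K$, with $\OO=T=K$.
\end{proof}

\begin{example}
The form $X_{1}^{2}+X_{2}^{2}$ gives an automorphism in $8$ variables, with integer
coefficients, which is wild over $\mathbb{R}$ and tame over $\C$. Selmer's cubic
$3X_{1}^{3}+4X_{2}^{3}+5X_{3}^{3}=0$ gives one which is tame over $\mathbb{R}$ and
over every $\Q_{p}$, but wild over $\Q$.
\end{example}

The next corollary relies on the recent theorem of Bhargava and Burungale \cite{BB}
that $\Z$ is a Diophantine subset of $\Q$. Neither that theorem nor the corollary is
used later.

\begin{corollary}
For every recursively enumerable set $S\subset \Z$ there is a family of automorphisms
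$F_{c}$, $c\in \Q$, in a fixed number of variables and with coefficients in $\Z[c]$,
such that $F_{c}$ is tame over $\Q$ if and only if $c\in S$.
\end{corollary}

\begin{proof}
By \cite{BB} and Theorem \ref{tw_DPRM} below, there is
$f\in \Z[c,X_{1},\ldots ,X_{l}]$ such that $f(c,X)=0$ has a rational solution exactly
when $c\in S$. We make this equation projective by a device going back to
R. M. Robinson (see \cite[\S II.7]{Smor}). Let $f^{*}$ be the homogenization of $f$ in
the variables $X_{i}$ by means of $X_{0}$, and consider the system
\begin{equation*}
f^{*}=0,\qquad U^{2}-2V^{2}=X_{0}Z_{0},\qquad
U^{2}=X_{1}^{2}+\cdots +X_{l}^{2}+Z_{0}^{2}+Z_{1}^{2}+\cdots +Z_{4}^{2}.
\end{equation*}
A rational solution with $X_{0}=0$ has $U=V=0$, and so it is trivial. Conversely, a
rational zero of $f(c,X)$ extends to a solution with $X_{0}=1$: take $U$ large, take
$V$ so close to $U/\sqrt{2}$ that $|Z_{0}|\leq 1$, and use the four squares theorem. A
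Veronese embedding turns the system into quadratic forms over $\Z[c]$, and we apply
Theorem \ref{tw_reduction} with $\OO=\Q$.
\end{proof}

\section{Some number theory\label{sec_number}}

From now on $k=\C$. We are going to construct systems $q$ for which $J(q)$ is always
$0$ or $\OO$, but no algorithm can tell which.

\subsection{Diophantine sets}

We use the theorem of Davis, Putnam, Robinson and Matiyasevich. The normal form below
is obtained from the usual statement by introducing a new unknown for each sum and
each product.

\begin{theorem}[\cite{Mat}, see also \cite{Davis}]
\label{tw_DPRM}For every recursively enumerable set $S\subset \Z$ there is a finite
system of equations in unknowns $n_{1},\ldots ,n_{M}$, each of one of the forms
\begin{equation}
n_{i}=1,\qquad n_{i}+n_{j}=n_{l},\qquad n_{i}n_{j}=n_{l},  \label{row_system}
\end{equation}
such that $S$ is the set of values of $n_{1}$ in its integer solutions.
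\end{theorem}

Let $S$ be the set which contains the $i$-th prime if and only if the $i$-th Turing
machine halts on the empty input, and which contains nothing else. It is recursively
enumerable and undecidable. We fix a system (\ref{row_system}) for this $S$.

\subsection{Elliptic curves and conics}

For $\lambda \in \C\setminus \{0,1\}$ let $C_{\lambda }\subset \PP^{2}$ be the
elliptic curve
\begin{equation*}
\eta ^{2}=t(t-1)(t-\lambda ).
\end{equation*}
The function $\eta $ is a morphism $C_{\lambda }\rightarrow \PP^{1}$ with a simple
zero at $(0,0)$. Put $C=C_{3}$. Its $j$-invariant $21952/9$ is not an algebraic
integer, so $\End (C)=\Z$ (see \cite[Chapter II, \S 6]{Silv}).

Consider the abelian variety
\begin{equation*}
\Ab=C\times C\times C_{\lambda },
\end{equation*}
with projections $P_{1},P_{2},P_{3}$ and function field $L$. Let
$\OO=\C[t_{1},t_{2},t_{3},\eta _{1},\eta _{2},\eta _{3}]\subset L$ be the coordinate
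ring of the product of the three affine curves. It is free of rank $8$ over
$T=\C[t_{1},t_{2},t_{3}]$, and we take the squarefree monomials in the $\eta _{i}$ as
its basis.

An $L$-point of one of our elliptic curves is a rational map from $\Ab$ to that curve.
Such a map is a morphism, and it is the sum of a homomorphism and a constant
\cite[\S \S 2--3]{Milne}. Let $C^{\prime },C^{\prime \prime }\in \{C,C_{\lambda }\}$.
For $\alpha \in C^{\prime }(L)$ and $\beta \in C^{\prime \prime }(L)$ we write
$\alpha \parallel \beta $ if the morphism
$(\alpha ,\beta ):\Ab\rightarrow C^{\prime }\times C^{\prime \prime }$ is \emph{not}
surjective. This relation depends only on the homomorphism parts of $\alpha $ and
$\beta $.

\begin{lemma}
\label{lem_parallel}Let $\alpha :\Ab\rightarrow C^{\prime }$ and
$\beta :\Ab\rightarrow C^{\prime \prime }$ be homomorphisms, and suppose that $\beta $
restricts to an isomorphism on one of the three factors of $\Ab$. Then
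$\alpha \parallel \beta $ if and only if $\alpha =\psi \beta $ for some
$\psi \in \Hom (C^{\prime \prime },C^{\prime })$.
\end{lemma}

\begin{proof}
We have $\Ab\cong \ker \beta \times C^{\prime \prime }$, so $\ker \beta $ is
connected. Hence the restriction of $\alpha $ to $\ker \beta $ is either zero or
surjective. In the first case $\alpha =\psi \beta $ and the image of
$(\alpha ,\beta )$ is a curve. In the second case $(\alpha ,\beta )$ is surjective.
\end{proof}

Write $\eta (\alpha )=(a_{1}:a_{0})$ and $\eta (\beta )=(b_{1}:b_{0})$ in
$\PP^{1}(L)$. With the pair $\alpha ,\beta $ we associate the equation
\begin{equation}
a_{1}b_{0}U^{2}+a_{0}b_{1}V^{2}=a_{0}b_{0}W^{2}  \label{row_conic}
\end{equation}
for an unknown point $(U:V:W)\in \PP^{2}(L)$. The following lemma is our version of
the argument in \cite{Eis}.

\begin{lemma}
\label{lem_conic}If $\alpha \parallel \beta $, then (\ref{row_conic}) has a solution
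which is a morphism $\Ab\rightarrow \PP^{2}$. Otherwise it has no solution in
$\PP^{2}(L)$.
\end{lemma}

\begin{proof}
Let $\alpha \parallel \beta $. The image $X$ of $(\alpha ,\beta )$ is a translate of a
proper abelian subvariety of $C^{\prime }\times C^{\prime \prime }$, so it is a point
or a smooth projective curve. The equation (\ref{row_conic}) is defined over $\C(X)$.
By Tsen's theorem, every ternary quadratic form over $\C(X)$ has a nontrivial zero.
This zero is a rational map from $X$ to $\PP^{2}$, hence a morphism, and we compose it
with $\Ab\rightarrow X$.

Now let $(\alpha ,\beta )$ be surjective. Being a translate of a surjective
homomorphism, it is a smooth morphism. So at a point of $\Ab$ lying over
$((0,0),(0,0))$ the functions $f_{1}=\eta (\alpha )$ and $f_{2}=\eta (\beta )$ are
part of a regular system of parameters $f_{1},f_{2},f_{3}$. A solution over $L$ would
give a nontrivial solution of
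\begin{equation*}
f_{1}U^{2}+f_{2}V^{2}=W^{2}
\end{equation*}
in $\C[[f_{1},f_{2},f_{3}]]$. But the lexicographically smallest monomials of those of
the three terms which are nonzero have exponents that differ modulo $2$. Hence the
smallest of them cannot cancel, a contradiction.
\end{proof}

\subsection{The system $\Sigma _{\lambda }$}

We introduce unknown points
\begin{equation*}
\alpha _{1},\ldots ,\alpha _{M},\ \beta _{1},\ldots ,\beta _{M},\ \gamma ^{\prime }
\in C(L),\qquad \gamma \in C_{\lambda }(L),
\end{equation*}
subject to the following conditions.

\begin{itemize}
\item[(i)] $\alpha _{i}\parallel P_{1}$, $\ \beta _{i}\parallel P_{2}$ and
$\ \alpha _{i}+\beta _{i}\parallel P_{1}+P_{2}$, for $i=1,\ldots ,M$.

\item[(ii)] For each equation of the system (\ref{row_system}), according to its form,
\begin{equation*}
\alpha _{i}=P_{1},\qquad \alpha _{i}+\alpha _{j}=\alpha _{l},\qquad \text{or}\qquad
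\alpha _{l}+\beta _{j}\parallel \alpha _{i}+P_{2}.
\end{equation*}

\item[(iii)] $\gamma \parallel P_{1}$, $\ \gamma ^{\prime }\parallel P_{3}$ and
$\ \alpha _{1}+\gamma ^{\prime }\parallel \gamma +P_{3}$.
\end{itemize}

Replace each occurrence of $\parallel $ by the equation (\ref{row_conic}), with its
own unknown point of $\PP^{2}(L)$. We denote the resulting system by
$\Sigma _{\lambda }$. Its solutions are $L$-points of $(\PP^{2})^{M^{\prime }}$ for a
fixed number $M^{\prime }$. We call a solution \emph{regular} if it is a morphism
$\Ab\rightarrow (\PP^{2})^{M^{\prime }}$. Put
\begin{equation*}
H_{\lambda }=\{\psi \varphi :\varphi \in \Hom (C,C_{\lambda }),\
\psi \in \Hom (C_{\lambda },C)\}\subset \End (C)=\Z.
\end{equation*}

\begin{proposition}
\label{prop_system}In every solution of $\Sigma _{\lambda }$, the homomorphism part of
$\alpha _{1}$ is $n_{1}P_{1}$ with $n_{1}\in S\cap H_{\lambda }$. Conversely, for
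every $n_{1}\in S\cap H_{\lambda }$ there is a regular solution with
$\alpha _{1}=n_{1}P_{1}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_conic}, every solution of $\Sigma _{\lambda }$ satisfies
(i)--(iii), and every tuple satisfying (i)--(iii) extends to a regular solution. The
conditions (i)--(iii) remain true when all points are replaced by their homomorphism
parts. So it suffices to solve them in homomorphisms, which we do by means of Lemma
\ref{lem_parallel}.

Condition (i) says that $\alpha _{i}=n_{i}P_{1}$ and $\beta _{i}=n_{i}P_{2}$ with the
same integer $n_{i}$. The last condition in (ii) then says that
\begin{equation*}
n_{l}P_{1}+n_{j}P_{2}=\psi (n_{i}P_{1}+P_{2})\qquad \text{for some }\psi \in \Z,
\end{equation*}
that is, $n_{l}=n_{i}n_{j}$. Thus (ii) says that $n_{1},\ldots ,n_{M}$ solve
(\ref{row_system}). Finally, (iii) says that $\gamma =\varphi P_{1}$,
$\gamma ^{\prime }=\psi P_{3}$ and
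\begin{equation*}
n_{1}P_{1}+\psi P_{3}=\psi ^{\prime }(\varphi P_{1}+P_{3})
\end{equation*}
for some $\varphi \in \Hom (C,C_{\lambda })$ and
$\psi ,\psi ^{\prime }\in \Hom (C_{\lambda },C)$. The last equality means that
$\psi ^{\prime }=\psi $ and $n_{1}=\psi \varphi $.
\end{proof}

\subsection{Passing to quadratic forms\label{subsec_forms}}

The curves $C_{\lambda }$, their group laws and the maps $\eta $ are defined over the
ring $\Q[\lambda ,1/(\lambda (\lambda -1))]$, and all conditions in
$\Sigma _{\lambda }$ are closed. Hence there are finitely many multihomogeneous
equations on $(\PP^{2})^{M^{\prime }}$, with coefficients in $\Z[\lambda ,t,\eta ]$,
which define $\Sigma _{\lambda }$ for every $\lambda \neq 0,1$. Multiplying each
equation by all monomials of a suitable multidegree, we may assume that all of them
have the same multidegree $(d,\ldots ,d)$, $d\geq 1$.

Let $\iota :(\PP^{2})^{M^{\prime }}\rightarrow \PP^{N-1}$ be the Segre--Veronese
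embedding of this multidegree. Its image is defined by quadrics with integer
coefficients, and our equations become linear forms on $\PP^{N-1}$. Let $q^{\lambda }$
consist of these quadrics and the squares of these linear forms. Then the nontrivial
zeros of $q^{\lambda }$, viewed as points of $\PP^{N-1}(L)$, are exactly the images of
the solutions of $\Sigma _{\lambda }$.

Now take $\lambda =3$ and a positive integer $e$. Let $\Sigma _{3,e}$ be the system
$\Sigma _{3}$ together with the condition $\alpha _{1}=eP_{1}$. Homogeneous
coordinates of $eP_{1}$ lying in $\Z[t_{1},\eta _{1}]$ can be computed from $e$ by the
addition formulas. The new condition is the vanishing of three $2\times 2$ minors,
which are linear in the coordinates of $\alpha _{1}$. We bring them to multidegree
$(d,\ldots ,d)$ and treat them as above. So $\Sigma _{3,e}$ corresponds to a system
$q^{3,e}$ of quadratic forms over $\Z[t,\eta ]$ \emph{in the same number $N$ of
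variables}, and this system is computable from $e$.

\begin{proposition}
\label{prop_J}(a) $J(q^{3,e})=\OO$ if $e\in S$, and $J(q^{3,e})=0$ otherwise.\newline
(b) $J(q^{\lambda })=\OO$ if $S\cap H_{\lambda }\neq \emptyset $, and
$J(q^{\lambda })=0$ otherwise.\newline
Both statements remain true if $\OO$ is replaced by a polynomial ring
$\OO[t_{4},\ldots ,t_{g}]$.
\end{proposition}

\begin{proof}
Note that $H_{3}=\Z$. By Proposition \ref{prop_system}, in both (a) and (b) the system
has a regular solution in the first case and no solution in the second. If there is no
solution, then $J=0$. A regular solution, composed with $\iota $, is a morphism
$\Ab\rightarrow \PP^{N-1}$. Near a closed point $\xi $ of $\operatorname{Spec}\OO$ it
is given by functions regular at $\xi $, one of which equals $1$. Multiplying them by
a common denominator which does not vanish at $\xi $, we get a zero $w\in \OO^{N}$
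with $w(\xi )\neq 0$. So $J$ is contained in no maximal ideal.

As for the last statement, zeros over $\OO$ remain zeros over
$\OO[t_{4},\ldots ,t_{g}]$. Conversely, the leading coefficient vector of a nontrivial
zero over $\OO[t_{4},\ldots ,t_{g}]$, with respect to a monomial order, is a
nontrivial zero over $\OO$.
\end{proof}

Put
\begin{equation*}
n_{0}=8N^{2}+N+5.
\end{equation*}
Given $n\geq n_{0}$, we carry out the construction of section \ref{sec_quadrics} over
$\OO[t_{4},\ldots ,t_{g}]$ with $g=3+n-n_{0}$. By (\ref{row_n}) it yields
automorphisms of $\C^{n}$. The multiplication table of our basis of $\OO$ has entries
in $\Z[\lambda ,t]$. So by (\ref{row_ah}) and (\ref{row_F}), the coefficients of
$F_{q^{3,e}}$ are integers computable from $e$, and the coefficients of
$F_{q^{\lambda }}$ are fixed polynomials in $\Z[\lambda ]$.

\section{The case of integer coefficients\label{sec_integer}}

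We can now prove the main result.

\begin{theorem}
\label{tw_main}Let $n\geq n_{0}$. There is no algorithm which decides whether a given
polynomial automorphism of $\C^{n}$ with integer coefficients is tame. More precisely,
this problem is equivalent to the halting problem.

The problem stays undecidable for automorphisms which are known to become tame in
$\C^{n+1}$. It is also undecidable whether a given component of a given automorphism
is a tame coordinate.
\end{theorem}

\begin{proof}
By Proposition \ref{prop_J}(a) and Theorem \ref{tw_reduction}, the automorphism
$F_{q^{3,e}}$ is tame if $e\in S$. If $e\notin S$, then it is wild and its last
component is not a tame coordinate. Since $F_{q^{3,e}}$ is computable from $e$, this
reduces the halting problem to each of the two recognition problems. By Corollary
\ref{cor_stable}, all these automorphisms become tame in $\C^{n+1}$.

Conversely, the decompositions of a given $F$ into elementary automorphisms, with
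prescribed length, degree bounds and modified variables, are the solutions of a finite
system of polynomial equations over $\Q$. By the Nullstellensatz, $F$ is tame over
$\C$ if and only if it is tame over $\ol{\Q}$. So a search through all compositions of
elementary automorphisms over $\ol{\Q}$ halts exactly when $F$ is tame.
\end{proof}

The next corollary makes precise the statement that the reductions of \cite{SU} have
no effective counterpart in high dimension. As usual, algebraic coefficients are given
as elements of an explicitly presented number field.

\begin{corollary}
Let $n\geq n_{0}$. There is no algorithm with the following properties. Given an
automorphism $F$ of $\C^{n}$ with algebraic coefficients, it either reports failure or
returns a tame $T$ with algebraic coefficients such that the sum of the entries of
$\mdeg (T\circ F)$ is smaller than that of $\mdeg F$; and it never reports failure
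when $F$ is tame and not affine.
\end{corollary}

\begin{proof}
Apply such an algorithm repeatedly. After finitely many steps it reports failure. Then
$F$ is tame if and only if the last automorphism obtained is affine. This contradicts
Theorem \ref{tw_main}.
\end{proof}

\section{The case of a fixed multidegree\label{sec_fixed}}

In the previous section the integer $e$ was stored in the point $eP_{1}$, whose
coordinates have degree growing with $e$. Here we store it in the curve
$C_{\lambda }$ instead.

\begin{theorem}
\label{tw_fixed}For every $n\geq n_{0}$ there is a sequence $(d_{1},\ldots ,d_{n})$
such that no algorithm decides whether a given automorphism $F$ of $\C^{n}$ with
algebraic coefficients and $\mdeg F=(d_{1},\ldots ,d_{n})$ is tame. The tame
automorphisms with this multidegree do not form a constructible set.
\end{theorem}

\begin{proof}
For each prime $p$ we can compute an algebraic number $\lambda _{p}\neq 0,1$ such that
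there is an isogeny $\varphi :C\rightarrow C_{\lambda _{p}}$ of degree $p$. For
example, we solve $\Phi _{p}(j(C),j(C_{\lambda }))=0$ for $\lambda $, where
$\Phi _{p}$ is the $p$-th modular polynomial. Since $\End (C)=\Z$, the groups
$\Hom (C,C_{\lambda _{p}})$ and $\Hom (C_{\lambda _{p}},C)$ are infinite cyclic. The
degree is a quadratic form on them and $p$ is squarefree, so they are generated by
$\varphi $ and by the dual isogeny $\widehat{\varphi }$, respectively. As
$\widehat{\varphi }\varphi =p$, we obtain
\begin{equation*}
H_{\lambda _{p}}=p\Z.
\end{equation*}
In particular, the numbers $\lambda _{p}$ are pairwise different.

The set $S$ consists of primes, so $S\cap p\Z\neq \emptyset $ if and only if $p\in S$.
By Proposition \ref{prop_J}(b) and Theorem \ref{tw_reduction},
\begin{equation}
F_{q^{\lambda _{p}}}\text{ is tame}\quad \Longleftrightarrow \quad p\in S.
\label{row_final}
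\end{equation}
The coefficients of $F_{q^{\lambda }}$ are polynomials in $\lambda $. Hence
$\mdeg F_{q^{\lambda }}$ takes one and the same value $(d_{1},\ldots ,d_{n})$ for all
but finitely many $\lambda $. By (\ref{row_final}), an algorithm for this multidegree
would decide whether $p\in S$ for all but finitely many primes $p$. Then $S$ would be
decidable, a contradiction.

Finally, infinitely many primes belong to $S$ and infinitely many do not. So the set
of those $\lambda $ for which $F_{q^{\lambda }}$ is tame of multidegree
$(d_{1},\ldots ,d_{n})$ is infinite and has infinite complement in $\C$. Such a set is
not constructible, which proves the last statement.
\end{proof}

\end{document}
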